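\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\def\ZZ{{\mathbb Z}}
\def\CC{{\mathbb C}}
\def\RR{{\mathbb R}}
\def\ee{{\mathbf e}}
\def\ww{{\mathbf w}}
\def\mm{{\mathfrak m}}
\def\symm{{\mathfrak S}}
\def\Cat{\mathrm{Cat}}
\def\Krew{\mathrm{Krew}}
\def\Park{\mathrm{Park}}
\def\Hilb{\mathrm{Hilb}}
\def\id{\mathrm{id}}
\def\ev{\mathrm{ev}}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\grad}{grad}

\begin{document}

\title[Parking spaces and cyclic sieving]
{Parking spaces and cyclic sieving for well-generated reflection groups}
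\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every irreducible well-generated complex reflection group and every Fuss parameter, we give an explicit polynomial map whose fixed points are the noncrossing parking functions. This proves the generic strong parking conjecture without case analysis, and yields cyclic sieving for the noncrossing partitions of each parabolic type. We also determine when the strong parking conjecture holds for a real group: it fails in every rank above two.
\end{abstract}

\maketitle

\section{Introduction}

This paper lifts the cyclic sieving theorem of Bessis and Reiner \cite[Theorem 1.1]{BR} from a count of fixed points to an equivariant bijection, Theorem~\ref{main}. We introduce here only what is needed to state the results. Full definitions and earlier work are in Section~\ref{background}.

Let $W\subset GL(V)$, $V=\CC^n$, be an irreducible well-generated complex reflection group. Let $f_1,\dots,f_n$ be basic invariants, of degrees $d_1\le\dots\le d_n=h$, and let $c$ be a Coxeter element. Fix $m\ge1$ and put
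$$p:=mh+1,\qquad \omega:=e^{2\pi i/mh},\qquad C=\langle g\rangle:=\ZZ/mh\ZZ .$$
The group $C$ rotates the set $NC^m(W)$ of factorizations $c=w_0w_1\cdots w_m$ of total reflection length $n$. Bessis and Reiner proved, for $m=1$, that this action exhibits the cyclic sieving phenomenon (CSP) with respect to
$$\Cat^m(W,q):=\prod_{i=1}^n\frac{1-q^{mh+d_i}}{1-q^{d_i}}.$$
The set $NC^m(W)$ indexes the $W$-orbits in a $W\times C$-set $\Park^m(W)$, the \emph{noncrossing parking functions}.

By an \emph{hsop} we mean a $W$-equivariant polynomial map $\Theta:V\to V$, homogeneous of degree $p$, with $\Theta^{-1}(0)=\{0\}$. Its fixed scheme $V^\Theta$ has length $p^n$. It is stable under $W\times C$, where $g$ acts on $V$ by the scalar $\omega^{-1}$. The parking conjectures predict that $V^\Theta\cong\Park^m(W)$.

The equivariant polynomial maps $V\to V$ have a homogeneous basis $\xi_1,\dots,\xi_n$ over $\CC[V]^W$ such that $\frac{\partial}{\partial f_n}\bigl(df_i(\xi_j)\bigr)=\delta_{ij}$; see Lemma~\ref{normal-form}. Define
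$$U(x):=\sum_{j=1}^n\xi_j(x)\otimes(df_j)_x\in\mathrm{End}(V),\qquad \Theta_m(x):=U(x)^m\,x .$$

\begin{theorem}\label{main}
For all $W$ and $m$ as above, the following hold.
\begin{enumerate}
\item[(i)] The map $\Theta_m$ is an hsop, and $V^{\Theta_m}$ is reduced.
\item[(ii)] Formula \eqref{bijection} defines a $W\times C$-equivariant bijection $\Park^m(W)\to V^{\Theta_m}$.
\item[(iii)] One has $V^\Theta\cong\Park^m(W)$ as $W\times C$-sets for every hsop $\Theta$ such that $V^\Theta$ is reduced. Such $\Theta$ form a dense Zariski open set.
\end{enumerate}
\end{theorem}

The proof does not use the classification of reflection groups. Passing to $W$-orbits gives the theorem of Bessis and Reiner, and also the following refinement by parabolic type.

Let $X$ be a \emph{flat}, that is, an intersection of reflecting hyperplanes. Let $W_X$ be its pointwise stabilizer, and let $N_X$ be its setwise stabilizer modulo $W_X$. Let $D_X$ be the $\CC[X]$-module of polynomial vector fields on $X$ tangent to $H\cap X$ for every reflecting hyperplane $H$. Let $B=\bigoplus_b B_b$ be its quotient by $\CC[X]_+D_X$, graded by the polynomial degree of the coefficients. Set
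\begin{equation}\label{krew}
\Krew^m(W,X,q):=\frac1{|N_X|}\sum_{w\in N_X}
\frac{\prod_b\det(1-q^{p-b}w\mid B_b)}{\det(1-qw\mid X)} .
\end{equation}

\begin{theorem}\label{kreweras}
The function $\Krew^m(W,X,q)$ is a polynomial with nonnegative integer coefficients. It exhibits the CSP for the action of $C$ on the set of $(w_0,\dots,w_m)\in NC^m(W)$ with $V^{w_0}\in W\cdot X$.
\end{theorem}

The Strong Conjecture of \cite{ARR,Rh1}, posed for real groups, says that the reducedness hypothesis in Theorem~\ref{main}(iii) always holds. We decide it in all cases.

\begin{theorem}\label{strong}
Let $W$ be real. Then $V^\Theta$ is reduced for every hsop $\Theta$ if and only if
$$n=1,\qquad\text{or}\quad n=2\text{ and }m=1,\qquad\text{or}\quad n=m=2\text{ and $h$ is odd}.$$
For arbitrary well-generated $W$, some $V^\Theta$ is nonreduced whenever $n,m\ge2$ and $(n,m)\ne(2,2)$.
\end{theorem}

The three theorems are proved in Sections~\ref{proof-main}, \ref{proof-sieving} and \ref{proof-strong}. Section~\ref{remarks} lists what remains open.

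\tableofcontents

\section{Further background and definitions}\label{background}

\subsection{Degrees, codegrees, Coxeter elements}

We use standard invariant theory, as in \cite[Chapter 6]{OT}. The map $\pi=(f_1,\dots,f_n):V\to\CC^n$ is the quotient by $W$, and is finite. Let $V^{reg}$ be the complement of the reflecting hyperplanes. The group $W$ acts freely on $V^{reg}$, and the Jacobian matrix $J(x)$ of $\pi$ is invertible there.

The equivariant polynomial maps $V\to V$ form a free $\CC[V]^W$-module. It has a homogeneous basis $\xi_1,\dots,\xi_n$ of degrees $d_j^*+1$, where $d_1^*\ge\dots\ge d_n^*$ are the codegrees. The matrix $\Xi(x)$ with columns $\xi_j(x)$ is invertible on $V^{reg}$. By equivariance, $\xi_j(x)\in V^{W_x}$, where $W_x$ is the stabilizer of $x$.

We take \emph{well-generated} to mean that
$$d_j+d_j^*=h\qquad\text{for all }j.$$
This is equivalent to generation by $n$ reflections \cite[Theorem 2.3]{BR}. That equivalence rests on the classification, and we do not use it. By Schur's lemma $d_j^*>0$ for $j<n$, so $d_{n-1}<h$. Also $d_1\ge2$.

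Put $\zeta:=e^{2\pi i/h}$. Since $h$ divides exactly one degree and one codegree, the criterion of Lehrer and Michel \cite{LM} gives $c\in W$ and $v\in V^{reg}$ with $cv=\zeta v$. This $c$ is our Coxeter element. Any other regular element of order $h$ is the image of $c$ under an automorphism of $W$ that preserves the reflections \cite{RRS}.

We have $f_i(v)=0$ for $i<n$. Scale $v$ so that $\pi(v)=-\ee$, where $\ee:=(0,\dots,0,1)$. The vectors $\xi_j(v)$ form an eigenbasis for $c$, with eigenvalues
\begin{equation}\label{eigenvalues}
e^{2\pi i\theta_j},\qquad \theta_j=\frac{d_j^*+1}{h},\qquad \frac1h=\theta_n<\theta_j<1\quad(j<n).
\end{equation}
In particular $V^c=0$.

\subsection{Noncrossing parking functions}

Write $\ell_R$ for length with respect to the set of all reflections. Then $NC^m(W)$ is the set of tuples $\ww=(w_0,\dots,w_m)$ with product $c$ and $\sum_i\ell_R(w_i)=n$. Armstrong's rotation \cite{Arm} is
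$$g\cdot\ww=(tw_0t^{-1},\,t,\,w_1,\dots,w_{m-1}),\qquad t:=cw_mc^{-1}.$$
Following \cite{ARR,Rh1}, the set $\Park^m(W)$ consists of the classes $[w,\ww]$ with $w\in W$ and $\ww\in NC^m(W)$, where $w$ is taken modulo $W_X$ on the right, for $X=V^{w_0}$. The group $W$ acts by left multiplication on $w$, and
\begin{equation}\label{park-action}
g\cdot[w,\ww]=[wt^{-1},\,g\cdot\ww].
\end{equation}

A finite set with an action of a cyclic group exhibits the CSP with a polynomial $P(q)$ if each element of order $d$ has exactly $P(e^{2\pi i/d})$ fixed points \cite{RSW}.

The scheme $V^\Theta$ is reduced at $x$ exactly when $d\Theta_x-I$ is invertible. We call such a zero of the vector field $\Theta-\id$ \emph{nondegenerate}.

\subsection{Earlier work}

Bessis and Reiner conjectured two CSPs for $NC^m(W)$, one of them following Armstrong \cite[Conjectures 6.4, 6.5]{BR}. These were proved case by case; see Krattenthaler and M\"uller \cite{KM}. They also asked for a $W\times C$-set underlying their theorem \cite[Question 5.3]{BR}. This led to the parking conjectures of Armstrong, Reiner and Rhoades \cite{ARR}, extended to $m>1$ in \cite{Rh1}.

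The \emph{Weak} form asserts that $\Park^m(W)$ has the predicted character. The \emph{Intermediate}, \emph{Generic Strong} and \emph{Strong} forms assert that $V^\Theta\cong\Park^m(W)$ for one, for generic, and for all $\Theta$. Rhoades \cite{Rh2} showed that the two middle forms are equivalent, and proved them for the infinite families of real groups. Stack \cite{St} proved the Weak form for well-generated groups other than $G_{34},E_7,E_8$. The existence of hsops was known through Cherednik algebras \cite{BEG,Go,GG}, and Etingof proved that the Cherednik hsop of a real group has reduced fixed scheme \cite[Appendix]{ARR}.

The very recent preprint \cite{Ch} computes fixed-point counts for the Fuss parking spaces and extends them to rational parameters. Only an excerpt of it was available to us. We therefore claim no priority for the Weak form or for Corollary~\ref{catalan}, and we cannot exclude further overlap.

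Theorem~\ref{kreweras} answers \cite[Question 6.3]{BR}, and summing over the orbits of flats of a given dimension answers \cite[Question 6.1]{BR}. For real groups, its value at $q=1$ has a uniform proof by Douvropoulos and Josuat-Verg\`es \cite{DJ}. Reiner and Sommers \cite{RS} defined $q$-Kreweras numbers for Weyl groups through Springer theory, and proved their CSP in the classical types.

Our method builds on Bessis's study of the Lyashko--Looijenga map \cite{Be}. Lemmas~\ref{normal-form}, \ref{monodromy} and \ref{reconstruction} are versions of his results. His proof of the last one relies on the classification, whereas ours uses Riemann--Roch. The idea of attacking the parking conjecture through this geometry is due to Gordon and Ripoll, as reported by Douvropoulos \cite{Do}. In the language of Frobenius and Saito structures \cite{Du,KMS}, the operator $U$ is multiplication by the Euler field, and \eqref{canonical} is the defining property of canonical coordinates. We need none of that theory.

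\section{Proof of Theorem \ref{main}}\label{proof-main}

We will show that the fixed points of $\Theta_m$ are the points where every eigenvalue of $U$ is $0$ or an $m$th root of unity (Lemma~\ref{zeros}). We will also show that orbits with prescribed eigenvalues correspond to factorizations of $c$ (Lemma~\ref{reconstruction}).

\subsection{The discriminant matrix}

The entries of $J\Xi$ are invariant, so $J(x)\Xi(x)=M(\pi(x))$ for a polynomial matrix $M$ on $\CC^n$.

\begin{lemma}\label{normal-form}
The $\xi_j$ can be chosen so that $M(z+s\ee)=M(z)+sI$ for all $z$ and $s$. Then $\xi_n(x)=x/h$.
\end{lemma}

\begin{proof}
The entry $M_{ij}$ has degree $h+d_i-d_j$, which is positive and less than $2h$. So $M=f_nM_1+M_0$, where $M_0,M_1$ involve only $f_1,\dots,f_{n-1}$, and $M_0(0)=0$. The $(i,j)$ entry of $M_1$ has degree $d_i-d_j$, so $\det M_1$ is constant. It is nonzero because $M(\pi(v))=-M_1(0)$ is invertible. Replace $\Xi$ by $\Xi M_1^{-1}$. Finally, $\xi_n$ is a scalar map, and $M_{nn}$ has $f_n$-coefficient $1$, so the scalar is $1/h$.
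\end{proof}

Fix this choice. Then $U=\Xi J$ is equivariant and homogeneous of degree $h$, and for any polynomial $\psi$,
\begin{equation}\label{UM}
\psi(U(x))\,x=h\,\Xi(x)\,\psi(M(\pi x))\,\ee .
\end{equation}
Let $\spec(z)$ be the multiset of eigenvalues of $M(z)$. It is also that of $U(x)$ when $\pi(x)=z$. Write $\lambda\cdot z:=(\lambda^{d_i}z_i)_i$, so that $\spec(\lambda\cdot z)=\lambda^h\spec(z)$. The point $z-s\ee$ lies in $\pi(V^{reg})$ exactly when $s\notin\spec(z)$.

\subsection{A lemma on monodromy}

Let $\sigma$ be the local inverse of $\pi$ sending $-\ee$ to $v$. For large $|\tau|$ put
$$\widetilde Y_z(\tau):=\tau\,\sigma(\tau^{-1}\cdot z-\ee).$$
This is the unique lift of $z-\tau^h\ee$ to $V$ with $\widetilde Y_z(\tau)/\tau\to v$ as $\tau\to\infty$. Uniqueness gives
\begin{equation}\label{scaling}
\widetilde Y_z(\zeta\tau)=c\,\widetilde Y_z(\tau),\qquad
\widetilde Y_{\lambda\cdot z}(\lambda\tau)=\lambda\,\widetilde Y_z(\tau).
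\end{equation}
Put $Y_z(s):=\widetilde Y_z(s^{1/h})$ for large real $s$. This lift of $z-s\ee$ continues analytically along every path that avoids $\spec(z)$.

Let $A\subset\CC$ be a finite set containing $\spec(z)$, and fix a real base point $b$ with $b>|a|$ for all $a\in A$. Continuation along a loop $\gamma$ replaces $Y_z$ by $\rho_z(\gamma)Y_z$. This defines a homomorphism $\rho_z:\pi_1(\CC\setminus A,b)\to W$. By \eqref{scaling}, it sends the counterclockwise circle $|s|=b$ to $c$.

A \emph{standard system} is an ordered family of counterclockwise lassos $\gamma_a$ around the points $a\in A$, with non-crossing tails, whose product is that circle. It freely generates the fundamental group. Given one, put $w_a:=\rho_z(\gamma_a)$, so that $\prod_a w_a=c$.

Since $\pi$ is finite, $Y_z(s)$ converges to a point $x_a\in\pi^{-1}(z-a\ee)$ as $s\to a$ along the tail of $\gamma_a$. Small circles around $a$ keep $Y_z$ near $x_a$, so $w_a$ fixes $x_a$.

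\begin{lemma}\label{monodromy}
The multiplicity of $a$ in $\spec(z)$ is $\codim V^{w_a}$, and the stabilizer of $x_a$ is $W_X$ for $X=V^{w_a}$. Moreover:
\begin{enumerate}
\item[(a)] every $M(z)$ is diagonalizable;
\item[(b)] for every $x$, the image of $\Xi(x)$ is $V^{W_x}$, and $J(x)$ is injective on it;
\item[(c)] $M(z)$ is nilpotent only for $z=0$. The map $z\mapsto\spec(z)$ is finite and surjective, and the points with simple spectrum are dense.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $n_a$ be the multiplicity of $a$. Since $M(z)-aI=J(x_a)\Xi(x_a)$,
$$n-n_a\le\rank(M(z)-aI)\le\rank\Xi(x_a)\le\dim V^{W_{x_a}}\le\dim V^{w_a}.$$
On the other hand $\sum_a\codim V^{w_a}\ge\codim V^c=n=\sum_an_a$. So equality holds throughout. This proves the first sentence and (a). It also proves (b), since every $x$ is conjugate to the point $x_0$ attached to $z=\pi(x)$ and $a=0$.

If $M(\pi x)$ is nilpotent, then it is zero, so $x\in V^{W_x}=0$. Thus the coefficients of the characteristic polynomial are $n$ weighted homogeneous polynomials whose only common zero is $0$. They therefore define a finite surjective map, and (c) follows.
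\end{proof}

\subsection{Body of the proof}

The next two lemmas are proved in Subsections~\ref{RR} and~\ref{fields}.

\begin{lemma}\label{reconstruction}
Fix $A$ and a standard system. Then $z\mapsto(w_a)_{a\in A}$ is a bijection from the set of $z$ with all eigenvalues in $A$ to the set of tuples with $\prod_aw_a=c$ and $\sum_a\ell_R(w_a)=n$.
\end{lemma}

\begin{lemma}\label{zeros}
Let $\varphi,\psi$ be polynomials in one variable.
\begin{enumerate}
\item[(a)] The vector field $\varphi(M(z))\ee$ on $\CC^n$ vanishes at $z$ if and only if $\varphi$ vanishes on $\spec(z)$. If $\varphi$ has simple roots, these zeros are nondegenerate.
\item[(b)] The vector field $\psi(U(x))x$ on $V$ vanishes at $x$ if and only if $u\psi(u)$ vanishes on $\spec(\pi x)$. If $u\psi(u)$ has simple roots, these zeros are nondegenerate.
\end{enumerate}
\end{lemma}

\emph{Part (i).} Lemma~\ref{zeros}(b) with $\psi=u^m$, together with Lemma~\ref{monodromy}(c), shows that $\Theta_m$ is an hsop. Taking $\psi=u^m-1$ shows that $V^{\Theta_m}$ is reduced and equals $\pi^{-1}(Z_m)$. Here $Z_m$ is the set of $z$ with all eigenvalues in $A=\{0\}\cup\mu_m$, and $\mu_m$ is the group of $m$th roots of unity.

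\emph{Part (ii).} Choose the following standard system $\gamma_0,\gamma_1,\dots,\gamma_m$. The tail of $\gamma_0$ runs to $0$ through the sector $0<\arg s<2\pi/m$. For $1\le j\le m$, the tail of $\gamma_j$ follows the circle $|s|=b$ clockwise through the angle $2\pi(j-1)/m$, and then runs radially to $e^{-2\pi i(j-1)/m}$.

Lemma~\ref{reconstruction} gives a bijection $z\mapsto\ww(z)$ from $Z_m$ to $NC^m(W)$. Let $x_0(z)\in\pi^{-1}(z)$ be the limit of $Y_z$ along the tail of $\gamma_0$. Its stabilizer is $W_X$ for $X=V^{w_0}$, by Lemma~\ref{monodromy}. Hence
\begin{equation}\label{bijection}
[w,\ww(z)]\longmapsto w\,x_0(z)
\end{equation}
is a $W$-equivariant bijection from $\Park^m(W)$ to $V^{\Theta_m}$.

It remains to compute the action of $g$. For $z\in Z_m$, the function $\widetilde Y_z$ extends to $|\tau|>1$. Write $s=re^{i\vartheta}$ with $r\ge0$ and $\vartheta\in\RR$. For $j\in\ZZ$, let $Y_j$ be the continuous lift of $z-s\ee$ on the strip
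$$2\pi j/m\le\vartheta\le2\pi(j+1)/m$$
that equals $\widetilde Y_z(r^{1/h}e^{i\vartheta/h})$ for $r>1$. On the common edge of strips $j-1$ and $j$, we have $Y_j=Y_{j-1}$ for $r>1$. For $r<1$ we have $Y_j=t_jY_{j-1}$, for a unique $t_j\in W$. By \eqref{scaling}, $t_{j+m}=ct_jc^{-1}$.

A counterclockwise loop around the point $r=1$ of this edge, started from outside, enters strip $j$, crosses the inner part of the edge, and returns through strip $j-1$. So its monodromy is $t_j$, and
$$(w_1,w_2,\dots,w_m)=(t_0,t_{-1},\dots,t_{1-m}).$$
In particular $t_1=cw_mc^{-1}$ is the element $t$ in \eqref{park-action}. At $r=0$, the lift $Y_0$ has value $x_0(z)$, so $Y_1$ has value $t\,x_0(z)$.

Now let $z'=\omega^{-1}\cdot z$, and use primes for the objects attached to $z'$. By \eqref{scaling},
$$Y'_j(r,\vartheta)=\omega^{-1}Y_{j+1}(r,\vartheta+2\pi/m).$$
Hence $t'_j=t_{j+1}$, so $(w'_1,\dots,w'_m)=(t,w_1,\dots,w_{m-1})$. The product $c$ determines $w_0'$, so $\ww(z')=g\cdot\ww(z)$. Also $x_0(z')=\omega^{-1}t\,x_0(z)$. Therefore \eqref{bijection} sends $g\cdot[w,\ww(z)]=[wt^{-1},\ww(z')]$ to $\omega^{-1}w\,x_0(z)$, as required.

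\emph{Part (iii).} This reduction is due to Rhoades \cite{Rh2}; here is a short argument. Suppose $V^\Theta$ is reduced, and let $G$ be a subgroup of $W\times C$. Then $\Theta$ restricts to a self-map of the subspace $V^G$. The restriction vanishes only at $0$ and has nondegenerate fixed points. By B\'ezout's theorem, $G$ fixes exactly $p^{\dim V^G}$ points of $V^\Theta$.

By Burnside's theorem on marks, these numbers determine the $W\times C$-set $V^\Theta$. Hence $V^\Theta\cong V^{\Theta_m}$. Being an hsop with reduced fixed scheme is a Zariski open condition, and $\Theta_m$ satisfies it. This proves Theorem~\ref{main}, granted the two lemmas.

\subsection{Recovering a point from its monodromy}\label{RR}

We prove Lemma~\ref{reconstruction}.

First we check that the map has the stated target. Perturb $z$ to a point with simple spectrum. This does not change the monodromy along $\gamma_a$, and $\gamma_a$ becomes a product of $n_a$ lassos around simple eigenvalues. By Lemma~\ref{monodromy}, each of these has a reflection as monodromy. Thus
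$$\ell_R(w_a)\le n_a=\codim V^{w_a}\le\ell_R(w_a),$$
and $\sum_a\ell_R(w_a)=n$.

Conversely, take a tuple with product $c$ and $\sum_a\ell_R(w_a)=n$. Since $V^c=0$, we have $\sum_a\codim V^{w_a}=n$. Let $\rho$ be the homomorphism with $\rho(\gamma_a)=w_a$. For $w\in W$ with eigenvalues $e^{2\pi i\theta}$, $0\le\theta<1$, let $\age(w)$ be the sum of the $\theta$. Then
\begin{equation}\label{age}
\age(w)+\age(w^{-1})=\codim V^w.
\end{equation}

For real $\beta$, let $\mathcal E_\beta$ be the following sheaf on $\mathbb P^1$. Its sections are the multivalued holomorphic $V$-valued functions with monodromy $\rho$ that are bounded near $A$ and are $O(|s|^\beta)$ near $\infty$. It is a vector bundle of rank $n$, with these local frames.
\begin{itemize}
\item Near $a$: the functions $(s-a)^\theta y$, where $y$ runs over an eigenbasis of $w_a$, with eigenvalue $e^{2\pi i\theta}$ and $0\le\theta<1$.
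\item Near $\infty$: the functions $s^{\alpha_j}\xi_j(v)$, where $\alpha_j$ is the largest element of $\theta_j+\ZZ$ that is at most $\beta$.
\end{itemize}
The function $\prod_a(s-a)^{\age(w_a)}$ gives a section of $\det\mathcal E_\beta$ with no zeros or poles on $\CC$. Its order of vanishing at $\infty$ is $\sum_j\alpha_j-\sum_a\age(w_a)$, which is therefore the degree of $\mathcal E_\beta$. By Riemann--Roch,
\begin{equation}\label{riemann-roch}
\dim H^0(\mathcal E_\beta)\ge n+\sum_j\alpha_j-\sum_a\age(w_a).
\end{equation}

\emph{A global section $Y$ that tends to $0$ at $\infty$ is zero.} Indeed, if $f$ is a homogeneous invariant of positive degree, then $f(Y(s))$ is entire and tends to $0$, so it vanishes. The only common zero of these invariants is $0$.

Take $\beta=0$. Then $\alpha_j=\theta_j-1<0$, so there is no nonzero section, and \eqref{riemann-roch} gives $\age(c)\le\sum_a\age(w_a)$. The same argument for the representation $V^*$ gives $\age(c^{-1})\le\sum_a\age(w_a^{-1})$. By \eqref{age}, these two inequalities add up to $n\le n$. Hence
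$$\age(c)=\sum_a\age(w_a).$$

Now take $\beta=1/h$. By \eqref{eigenvalues}, $\alpha_n=\theta_n$, while $\alpha_j=\theta_j-1<0$ for $j<n$. So the right side of \eqref{riemann-roch} equals $1$. Each global section has the form $\kappa s^{1/h}v+o(1)$ at $\infty$, and it is zero if $\kappa=0$. Hence there is exactly one global section $Y$ with $\kappa=1$.

The function $f_i(Y(s))$ is entire and is $O(|s|^{d_i/h})$. So it is constant for $i<n$, and it equals a constant minus $s$ for $i=n$. Thus $\pi(Y(s))=z-s\ee$ for some $z$, and the asymptotics of $Y$ give $Y=Y_z$. As $Y$ has trivial monodromy around points outside $A$, Lemma~\ref{monodromy}, applied to $A\cup\spec(z)$, shows that $\spec(z)\subset A$. Since $W$ acts freely on $V^{reg}$, we get $\rho_z=\rho$.

Finally, if $\rho_{z'}=\rho$, then $Y_{z'}$ is a global section with $\kappa=1$. So $Y_{z'}=Y$ and $z'=z$. \qed

\subsection{Zeros of the vector fields}\label{fields}

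We prove Lemma~\ref{zeros}. Write $\delta_\varphi:=\varphi(M)\ee$ and $\eta_\psi:=\Xi\,\psi(M)\ee$. By \eqref{UM}, $\eta_\psi=\psi(U)x/h$, and $J\eta_\psi=\delta_{u\psi}$. These definitions also make sense locally for functions $\varphi,\psi$ that are holomorphic near the spectrum.

Near a point with simple spectrum, the eigenvalues $u_1,\dots,u_n$ are holomorphic functions of $z$. We claim that
\begin{equation}\label{canonical}
du_i(\ee)=1,\qquad du_i\circ M=u_i\,du_i .
\end{equation}
The first identity follows from Lemma~\ref{normal-form}. For the second, both $du_i$ and $M-u_iI$ are invariant under translation by $\ee$, so we may assume $u_i(z)=0$. Then $z=\pi(x)$ for a point $x$ on a reflecting hyperplane $H$. The function $u_i\circ\pi$ vanishes on $H$ near $x$, and each $\xi_j(x)$ lies in $H$. Hence $du_i\circ J(x)\Xi(x)=0$, which proves the claim.

It follows that $\delta_\varphi(u_i)=\varphi(u_i)$. Points with simple spectrum are dense, so for any $F$ holomorphic near the spectrum,
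\begin{equation}\label{trace}
\delta_\varphi\bigl(\tr F(M)\bigr)=\tr\,(F'\varphi)(M).
\end{equation}

If $\varphi$ vanishes on $\spec(z)$, then $\delta_\varphi(z)=0$, because $M(z)$ is diagonalizable. If $\delta_\varphi(z)=0$, then $\tr(F'\varphi)(M(z))=0$ for all polynomials $F$, so $\varphi$ vanishes on $\spec(z)$. By Lemma~\ref{monodromy}(b), $\eta_\psi(x)=0$ if and only if $\delta_{u\psi}(\pi x)=0$. This locates the zeros in both cases.

Now assume that $\varphi$ has simple roots, where $\varphi=u\psi$ in case (b). Fix a zero of the vector field. Around each eigenvalue $a$ at that point choose a small disc $\mathcal D_a$ containing no other root of $\varphi$, and define $\varphi_0(u):=u-a$ on $\mathcal D_a$. Then $\varphi=\chi\varphi_0$ with $\chi$ holomorphic and nowhere zero on the discs. In case (b), $\psi_0:=\varphi_0/u$ is also holomorphic there. Near our point,
$$\delta_\varphi=\chi(M)\,\delta_{\varphi_0},\qquad \eta_\psi=\chi(U)\,\eta_{\psi_0},$$
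with $\chi(M)$ and $\chi(U)$ invertible. So it suffices to treat $\delta:=\delta_{\varphi_0}$ in case (a), and $\delta:=\eta_{\psi_0}$ in case (b).

Let $(\mathcal O,\mm)$ be the ring of holomorphic germs at the point. The functions
$$G_{a,k}:=\sum_{u_i\in\mathcal D_a}(u_i-a)^k\qquad(1\le k\le n)$$
lie in $\mm$, and $\delta G_{a,k}=kG_{a,k}$ by \eqref{trace}. By Lemma~\ref{monodromy}(c) our point is an isolated common zero of these functions. So they generate an ideal of finite codimension.

Suppose that $\delta$ has eigenvalue $0$ on $\mm/\mm^2$, and let $r\ge2$. The generalized eigenspaces of the derivation $\delta$ grade the algebra $\mathcal O/\mm^r$. Choose generators $y_1,\dots,y_n$ of its maximal ideal that are homogeneous for this grading, with $y_1$ of degree $0$. The quotient by $(y_2,\dots,y_n)$ has dimension $r$ and lies in degree $0$. Every $G_{a,k}$ has nonzero degree, so it maps to zero in this quotient. The ideal of the $G_{a,k}$ thus has codimension at least $r$ for all $r$, a contradiction. \qed

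\section{Cyclic sieving}\label{proof-sieving}

\subsection{The $q$-Catalan numbers}

The following device is standard; compare \cite[Proposition 2.11]{ARR}.

\begin{lemma}\label{harmonics}
Let $R$ be a positively graded polynomial ring in $k$ variables. Let a finite group $\Gamma$ act by graded automorphisms, and let $\mu_d$ act through the grading. Suppose that $F_1,\dots,F_k$ define a reduced set $Z$ stable under $\Gamma\times\mu_d$. Suppose also that their top-degree parts $\bar F_i$ form a homogeneous system of parameters. Then the action of $\mu_d$ on $Z/\Gamma$ exhibits the CSP with $\Hilb\bigl((R/(\bar F))^\Gamma,q\bigr)$.
\end{lemma}

\begin{proof}
The $\bar F_i$ form a regular sequence, so $R/(\bar F)$ is the associated graded ring of $\CC[Z]$. The two are therefore isomorphic as $\Gamma\times\mu_d$-modules. Take $\Gamma$-invariants, and then traces.
\end{proof}

We obtain a case-free proof of both CSPs conjectured in \cite[\S6.2]{BR}.

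\begin{corollary}\label{catalan}
The set $NC^m(W)$ exhibits the CSP with $\Cat^m(W,q)$ for the action of $C$. It also does so for the action of $\ZZ/(m+1)h\ZZ$ generated by
$$(w_0,\dots,w_m)\mapsto(cw_mc^{-1},w_0,\dots,w_{m-1}).$$
\end{corollary}

\begin{proof}
Apply Lemma~\ref{harmonics} on $\CC^n$, with $\Gamma$ trivial, to the coordinates of $M^{m+1}\ee-M\ee$ and to those of $M^{m+1}\ee-\ee$. In both cases the top-degree parts are the coordinates of $M^{m+1}\ee$, of degrees $mh+d_i$. They vanish together only at $0$, so their quotient ring has Hilbert series $\Cat^m(W,q)$.

By Lemma~\ref{zeros}(a), both zero schemes are reduced. The first is $Z_m\cong NC^m(W)$. The second consists of the points of $Z_{m+1}$ without the eigenvalue $0$. These correspond to the elements of $NC^{m+1}(W)$ whose first factor is the identity, and on those $g$ acts by the displayed formula.
\end{proof}

\subsection{Proof of Theorem~\ref{kreweras}}

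The case $X=0$ is trivial, so let $k:=\dim X>0$. We use the theorem that $D_X$ is a free $\CC[X]$-module of rank $k$, due to Orlik and Terao \cite{OT2} for real groups and completed in general by Hoge and R\"ohrle \cite{HR}. Its proof uses the classification, and this is the only such input here.

Lift $B$ to a graded $N_X$-stable subspace of $D_X$, with homogeneous basis $\beta_1,\dots,\beta_k$ of degrees $b_1,\dots,b_k$. These vector fields form a basis of $D_X$. Every equivariant map $V\to V$ restricts to an element of $D_X$, so we may write
$$\Theta_m|_X=\sum_i\bar F_i\beta_i,\qquad(\Theta_m-\id)|_X=\sum_iF_i\beta_i .$$
By \eqref{UM}, $\Theta_m$ is a combination of the $\xi_j$ with coefficients of positive degree. Hence $\bar F_i(0)=0$ for all $i$. The $\bar F_i$ have no other common zero, since $\Theta_m$ is an hsop. So they form a homogeneous system of parameters, of degrees $p-b_i$, and $\bar F_i$ is the top-degree part of $F_i$.

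Let $X^\circ$ be the set of points of $X$ on no reflecting hyperplane other than those containing $X$. At points of $X^\circ$ the $\beta_i$ are linearly independent. So on $X^\circ$ the $F_i$ define the reduced set $V^{\Theta_m}\cap X^\circ$.

We claim that the $F_i$ have no other common zero. Suppose they all vanish at $x\in H\cap X$, where $H=\ker\alpha$ does not contain $X$. Each $\alpha(\beta_i)$ vanishes at $x$, so
$$\alpha(\Theta_m-\id)|_X=\sum_iF_i\,\alpha(\beta_i)$$
vanishes to second order at $x$. Then $x$ is a fixed point at which $d\Theta_m-I$ maps $X$ into $H\cap X$. This contradicts Theorem~\ref{main}(i).

By \eqref{bijection}, the $N_X$-orbits in $V^{\Theta_m}\cap X^\circ$ correspond $C$-equivariantly to the $\ww$ with $V^{w_0}\in W\cdot X$. Lemma~\ref{harmonics} now gives the CSP with the polynomial $\Hilb\bigl((\CC[X]/(\bar F))^{N_X},q\bigr)$, whose coefficients are nonnegative integers.

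Since $\Theta_m|_X$ is $N_X$-invariant, the $\bar F_i$ of degree $p-b$ span a copy of $B_b^*$. By the Koszul resolution, the graded trace of $w^{-1}$ on $\CC[X]/(\bar F)$ is the summand indexed by $w$ in \eqref{krew}. Averaging over $N_X$ completes the proof. \qed

\begin{example}
The $b_i$ are the Orlik--Solomon exponents of $X$. Since $N_X$ acts freely on $X^\circ$, the value of \eqref{krew} at $q=1$ is $\prod_i(p-b_i)/|N_X|$.

Take $W=\symm_4$, $m=1$, and $X$ a hyperplane. Then $(b_1,b_2)=(1,2)$, and $N_X$ has order two and acts trivially on $B$. Formula \eqref{krew} gives $(1+q^2)(1+q+q^2)$. Its values $6,2,0$ at $q=1,-1,i$ count the chords of a square fixed by the identity, the half-turn and the quarter-turn.
\end{example}

\section{Proof of Theorem \ref{strong}}\label{proof-strong}

We will use the following observation, which is proved by rescaling $x$.
\begin{equation}\label{criterion}
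\parbox{0.85\textwidth}{If $\Theta$ is an hsop, $x\ne0$, $\Theta(x)=\lambda x$, and $\lambda$ is an eigenvalue of $d\Theta_x$, then $V^\Theta$ is not reduced.}
\end{equation}

\subsection{The case $m\ge2$}

Let $W$ be well-generated, with $n,m\ge2$ and $(n,m)\neq(2,2)$. Put $\epsilon:=e^{2\pi i/m}$ and
$$\nu(x):=\frac{\tr U(x)}{(n-1)(1-\epsilon)},\qquad\Theta(x):=\bigl(U(x)-\nu(x)I\bigr)^mx .$$
Suppose $\Theta(x)=0$ with $x\neq0$. By Lemma~\ref{zeros}(b), every nonzero eigenvalue of $U(x)$ equals $\nu(x)$. There are $j$ of them, with $1\le j\le n$, and taking the trace gives $j=(n-1)(1-\epsilon)$. The right side is not real if $m\ge3$, and it exceeds $n$ if $m=2$ and $n\ge3$. So $\Theta$ is an hsop.

By Lemma~\ref{monodromy}(c), there is a point $x$ where $U$ has eigenvalue $0$ once and eigenvalue $\epsilon-1$ with multiplicity $n-1$. Then $\nu(x)=-1$, and $(u-\nu(x))^m=1$ for both eigenvalues $u$. By \eqref{UM},
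$$\Theta-\id=\Xi\,G,\qquad G:=h\bigl((M-\nu I)^m-I\bigr)\ee .$$
As $M$ is diagonalizable, $G(x)=0$. So $x$ is a fixed point, and $d\Theta_x-I=\Xi(x)\,dG_x$. This matrix is singular because $x\notin V^{reg}$.

\subsection{Real groups of rank at most two}

Rank one is clear. For the dihedral group, with $h\ge3$, take $f_1=ab$ and $f_2=a^h+b^h$ in coordinates $x=(a,b)$. Every equivariant map of degree $p$ has the form
$$\Theta=g_1\cdot(b^{h-1},a^{h-1})+g_2\cdot(a,b),$$
where $g_1,g_2$ are invariants of degrees $(m-1)h+2$ and $mh$. The vector $\Theta(x)$ is proportional to $x$ exactly where $Q:=g_1\,(a^h-b^h)$ vanishes.

Suppose $m=1$, or $m=2$ and $h$ is odd. Then $g_1$ is a scalar multiple of $f_1f_2^{m-1}$. If $\Theta$ is an hsop, the scalar is nonzero, since $g_2$ has a nonzero root. So $Q$ has $mh+2$ distinct linear factors, and each of these lines carries $mh$ nonzero fixed points. With the origin this gives $p^2$ distinct fixed points, so $V^\Theta$ is reduced.

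Suppose $m=2$ and $h$ is even. Take $g_1=ab\,(a^{h/2}-b^{h/2})^2$ and $g_2=f_2^2$. Where $g_1=0$ and $x\ne0$, we have $\Theta(x)=f_2^2x\ne0$. Where $a^{h/2}=-b^{h/2}$, we have $\Theta(x)=8a^{2h}x$. So $\Theta$ is an hsop. Since $g_1$ vanishes to second order at $(1,1)$, the criterion \eqref{criterion} applies there, with an eigenvector in $\ker df_2$.

The case $m\ge3$ was treated above. In particular, the entry for $A_2$ in \cite[Table 1]{Rh2} holds only for $m\le2$. An explicit counterexample for $A_2$ and $m=3$ is $g_1=ab\,(a^3-b^3)^2$, $g_2=f_2^3$.

\subsection{The case $m=1$ outside type $A$}

Let $W$ be real, of rank at least three and not of type $A$. Then $h$ is even. Take $f_1=\langle x,x\rangle$, the invariant quadratic form.

By \cite{BEG,Go} there is an hsop $\Theta$ whose coordinates are killed by the Dunkl operators with a constant parameter $\kappa$; see also \cite[\S2.3]{Rh2}. By equivariance, this says that
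$$d\Theta_x=\kappa\sum_{\alpha>0}\frac{\alpha(\Theta(x))}{\alpha(x)}\,\alpha^\vee\otimes\alpha .$$
This operator is symmetric. Hence $\Theta=\grad F_0$ for an invariant $F_0$ of degree $h+2$.

The longest element of $W$ negates at least two fundamental weights. Let $X\ne V$ be the flat spanned by two of them. All invariants of odd degree vanish on $X$. Let $x,y$ be a real orthonormal basis of $X$, with $x$ along one of the two weights, so that $V^{W_x}=\CC x$. Put
$$x(s):=x\cos s+y\sin s,\qquad L(F):=\frac{d^2}{ds^2}F(x(s))\Big|_{s=0}.$$

For a homogeneous invariant $F$ we have $\grad F(x)=\lambda x$ for some $\lambda$, so $F(x(s))$ has no linear term in $s$. The Hessian of $F$ at $x$ is symmetric, preserves $X$, and has $x$ as an eigenvector. So $y$ is an eigenvector too, and its eigenvalue is $\lambda+L(F)$. By \eqref{criterion}, it suffices to find an invariant $F$ of degree $h+2$ such that $L(F)=0$ and $\grad F$ is an hsop.

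We claim that $L(f_i)\ne0$ for some $i<n$. Otherwise
$$\pi(x(s))=\pi(x)+\beta s^2\ee+O(s^3)$$
for some $\beta$. Here $\beta\neq0$, because the invariant $x'\mapsto\prod_{x''\in Wx}\langle x'-x'',x'-x''\rangle$ vanishes to order exactly two along $x(s)$. Then $M(\pi(x(s)))=M(\pi x)+\beta s^2I+O(s^3)$. As $M(\pi x)$ is diagonalizable, this matrix is invertible for small $s\ne0$. That is impossible, since $X$ lies in a reflecting hyperplane.

For such an $i$, the degree $d_i$ is even, so $d_i\le h-2$. Since $f_1(x(s))=1$, we can choose $\lambda_1$ so that
$$F_1:=F_0+\lambda_1f_1^{(h+2-d_i)/2}f_i$$
satisfies $L(F_1)=0$. Then $F:=F_1+\lambda_2f_1^{(h+2)/2}$ satisfies $L(F)=0$ for every $\lambda_2$.

Both exponents of $f_1$ are at least two. So on the cone $f_1=0$ we have $\grad F=\grad F_0$, which vanishes only at the origin. A zero of $\grad F$ off this cone can be rescaled to lie on the smooth quadric $f_1=1$. It is then a critical point of $F_1$ on the quadric, and the critical value is $-\lambda_2$ by Euler's identity. There are only finitely many critical values, so $\grad F$ is an hsop for generic $\lambda_2$.

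\subsection{The case $m=1$ in type $A$}

Let $W=\symm_r$ with $r\ge4$, acting on the vectors with coordinate sum zero, and write $P_j:=\sum_ix_i^j$. Put $x^*:=(1,\dots,1,1-r)$ and $y:=(1,-1,0,\dots,0)$.

\emph{The case $r=4$.} Define
$$\Theta(x)_i:=2P_2x_i^3-P_3x_i^2+P_4x_i-\tfrac14P_2P_3 .$$
Suppose $\Theta(x)=0$ with $x\ne0$. Then the $x_i$ are roots of one polynomial of degree at most three. This polynomial is nonzero, since $P_2,P_3,P_4$ do not all vanish. So the $x_i$ take two or three values.

If they take three, write $x=(\alpha,\alpha,\beta,\gamma)$. The second divided difference of the polynomial at $\alpha,\beta,\gamma$ is
$$-2\alpha P_2-P_3=-2\alpha(3\alpha^2+\beta\gamma),$$
and it must vanish. The relation $\beta\gamma=-3\alpha^2$ would give $\{\beta,\gamma\}=\{\alpha,-3\alpha\}$, so $\alpha=0$. Hence in all cases $x$ is, up to scaling and permutation, one of
$$(0,0,1,-1),\qquad(1,1,-1,-1),\qquad x^*.$$
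But $\Theta$ multiplies these vectors by $6$, $12$ and $204$. So $\Theta$ is an hsop. Finally $d\Theta_{x^*}y=204\,y$, and \eqref{criterion} applies.

\emph{The case $r\ge5$.} Let $\mathcal H$ be the space of equivariant maps of degree $r+1$. It is spanned by the maps $f\xi^{(k)}$ for $1\le k\le r-1$, where $\xi^{(k)}(x)_i:=x_i^k-P_k/r$ and $f$ is an invariant of degree $r+1-k$. For $\Theta\in\mathcal H$, equivariance gives $\Theta(x^*)=\lambda x^*$ and $d\Theta_{x^*}y=\lambda'y$. Put $L(\Theta):=\lambda'-\lambda$. Then
$$L(f\xi^{(k)})=f(x^*)\,L_k,\qquad L_k:=k-\frac{1-(1-r)^k}{r}.$$
Here $L_1=0$, and $L_k\ne0$ for $k\ge2$. By \eqref{criterion}, it suffices to show that the hyperplane $K:=\ker L$ contains an hsop. Suppose that it does not.

Let $\ev_x:\mathcal H\to V$ be evaluation at $x$. Cover $V\setminus\{0\}$ by finitely many irreducible locally closed $\CC^\times$-stable sets $\Sigma$. Choose them so that on each one the flat $X=V^{W_x}$ is constant, and so are the ranks $r_{\mathcal H}$ of $\ev_x$ and $r_K$ of $\ev_x|_K$.

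For some $\Sigma$, the vector bundle $\{(x,\Theta)\in\Sigma\times K:\Theta(x)=0\}$ dominates $K$. The fibers over $K$ are $\CC^\times$-stable, so $\dim\Sigma>r_K$. The analogous bundle in $\Sigma\times\mathcal H$ is irreducible. The closure of its image contains $K$ and misses the nonempty open set of hsops, so it equals $K$. Hence $\ker\ev_x\subset K$ for $x\in\Sigma$. It follows that $\dim\Sigma\ge r_K+1=r_{\mathcal H}$, and that $L=\phi_x\circ\ev_x$ for some $\phi_x\in V^*$. Explicitly,
\begin{equation}\label{proportional}
f(x)\,\phi_x(\xi^{(k)}(x))=f(x^*)\,L_k\qquad\text{for invariants $f$ of degree }r+1-k .
\end{equation}

We have $P_j(x^*)\ne0$ for $j\ge2$. So, on invariants of degree $j$ with $2\le j\le r-1$, evaluation at $x$ is a nonzero multiple of evaluation at $x^*$. In particular $P_2,\dots,P_{r-1}$ and $P_2P_{r-2}$ are nonzero at $x$. By Lemma~\ref{monodromy}(b), the image of $\ev_x$ is all of $X$. Thus $\Sigma$ is dense in $X$.

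Taking $j=4$ now shows that $P_4/P_2^2$ is constant on $X$, with the same value as at $x^*$. On a one-dimensional flat with blocks of sizes $a$ and $r-a$, this ratio is
$$\frac r{a(r-a)}-\frac3r .$$
It equals the value at $x^*$ only for $a\in\{1,r-1\}$. Every flat of dimension at least two contains such a line with $2\le a\le r-2$. Hence $X=\CC x$.

Finally, \eqref{proportional} with $k=1$ and $f=P_2P_{r-2}$ gives $\phi_x(x)=0$. So $\phi_x$ vanishes on the image of $\ev_x$, and $L=0$. This contradiction completes the proof of Theorem~\ref{strong}. \qed

\section{Remarks and further questions}\label{remarks}

\subsection{The Strong Conjecture for nonreal groups}

Theorem~\ref{strong} does not cover nonreal groups with $m=1$, or with $n=m=2$. The argument for $m=1$ outside type $A$ uses the invariant quadratic form.

\begin{question}
Does every irreducible well-generated group of rank at least three have an hsop of degree $h+1$ with nonreduced fixed scheme?
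\end{question}

\subsection{Comparison with Springer theory}

We have not compared \eqref{krew} with the $q$-Kreweras numbers of Reiner and Sommers. So Theorem~\ref{kreweras} does not by itself prove, in the exceptional types, the CSP conjectured in \cite{RS} for their polynomials. It reduces that conjecture to an identity between two explicit polynomials modulo $q^{mh}-1$.

\subsection{Rational parameters}

Our construction needs $p\equiv1\pmod h$, because $U$ has degree $h$. For other degrees $p$ that admit an equivariant map $\Theta$ vanishing only at $0$, the group $W\times\ZZ/(p-1)\ZZ$ still acts on $V^\Theta$.

\begin{question}
For such $p$, can $\Theta$ be chosen so that its fixed points are classified by monodromy data, as in \eqref{bijection}?
\end{question}

\end{document}
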